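\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{natbib}
\bibpunct[, ]{(}{)}{,}{a}{}{,}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{property}{Property}

\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\sep}{sep}

\title{A Tight Bound for Separating Axis-Parallel Rectangles\\ with Guillotine Cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines, up to a constant factor, how many of $n$ disjoint axis-parallel rectangles can always be separated by guillotine cuts. A guillotine cut divides one piece of a sheet in two along a straight line and destroys every rectangle it passes through. Pach and Tardos showed in 2000 that $\Omega(n/\log n)$ rectangles can always be separated, and asked whether a constant fraction can. The answer is negative: the worst-case number is $\Theta(n/\log^* n)$, where $\log^*$ is the iterated logarithm. The cutting procedure that attains this bound uses only horizontal and vertical cuts, while the matching examples resist cuts in every direction. Both proofs have parallels with the water-filling partition introduced by Levi, Perakis and Zhang for inventory problems. The cutting procedure fills regions to a fixed mass and splits them recursively. The examples are analyzed through the first split that falls inside a given window.
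\end{abstract}

\section{Introduction}

The cutting problem studied in this paper arises when parts are cut from sheets of glass, wood or metal. The cutter takes one piece of the sheet and divides it along a straight line, from edge to edge. This operation is called a \emph{guillotine cut}. Given a layout of disjoint parts, the cutter applies such cuts repeatedly, with the goal of ending with as many intact parts as possible, each on its own piece.

Some loss is unavoidable, even for four rectangles arranged as a pinwheel. Urrutia asked whether a constant fraction of any family of disjoint convex sets can be saved. \citet{PT00} showed that this fails for line segments. For axis-parallel rectangles, they proved that $\Omega(n/\log n)$ of $n$ can be saved and left open whether $\Omega(n)$ can.

The rectangle case is tied to the maximum independent set of rectangles problem (MISR), which asks for a largest disjoint subfamily of a given family of rectangles. \citet{Abed15} conjectured that $\Omega(n)$ rectangles can always be saved with axis-parallel cuts. They showed that a simple dynamic program would then be a constant-factor approximation for the MISR. To our knowledge, the worst-case number of saved rectangles was so far known only to lie between $\Omega(n/\log n)$ and $O(n)$.

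\subsection{Main contribution}

For a family $\F$ of disjoint axis-parallel rectangles, let $\sep(\F)$ be the largest number of members that can be separated by horizontal and vertical guillotine cuts. Let $\sep^*(\F)\ge\sep(\F)$ be the same number when cuts may have any direction. Logarithms are to base $2$, and $\log^* n$ is the number of times the logarithm must be applied to $n$ to reach a value of at most $1$.

\begin{theorem}\label{thm:main}
There are constants $c_1,c_2>0$ such that the following hold for all $n\ge2$.
\begin{enumerate}
\item[(a)] Every family $\F$ of $n$ disjoint axis-parallel rectangles has $\sep(\F)\ge c_1 n/\log^* n$.
\item[(b)] Some family $\F$ of $n$ disjoint axis-parallel rectangles has $\sep^*(\F)\le c_2 n/\log^* n$.
\end{enumerate}
\end{theorem}

Part (b) answers the question of Pach and Tardos in the negative and disproves the conjecture of Abed et al. Part (a) improves the $\Omega(n/\log n)$ guarantee and shows that (b) is tight. It follows that the dynamic program for the MISR, which returns a largest subfamily separable by axis-parallel cuts, has worst-case approximation ratio $\Theta(\log^* n)$. The proofs are self-contained, and the constants are not optimized.

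\subsubsection{Proof Overview}

The proofs have parallels with the water-filling partition of \citet{LPZ26}. They fill a region with a fixed amount of mass from a fractional solution, split the time horizon at the median of that region, and recurse. Their analysis uses two facts. The number of splits is proportional to the total mass, and a demand window can be understood by examining the first split that falls inside it.

The first fact has an analogue in part (a). Filling regions with about $\log^2 n$ rectangles each gives a cutting with $O(n/\log^2 n)$ cuts, in which each rectangle meets $O(1)$ cuts. The rectangles that avoid these cuts lie in small pieces and are handled recursively. The others are strung along few segments, and a second cutting, which splits at medians, saves a constant fraction of them up to a small additive loss. The recursion has $O(\log^* n)$ stages, and the best stage gives the bound.

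An analogue of the second fact appears in part (b), where it is used against the cutter. To save a stack of long bars, the cutter must split the stack recursively. In any window of the stack, the first split is far from most bars of the window. Hence a typical saved bar has a split above or below it at every distance scale. Copies of a smaller hard family are placed at both ends of each bar, stretched so that such splits destroy a quarter of them. Saving the bar then gains no more than it costs. Each round of this construction adds a constant to the ratio of the size of the family to the number saved.

\subsection{Literature Review}

The closest earlier work is that of \citet{PT00} and \citet{Abed15}. The latter paper proves that a constant fraction of axis-parallel squares can be saved, and gives examples in which axis-parallel cuts save only about half. \citet{KP20} improved the constants for squares and treated further special classes. \citet{Ajw26} recently applied computer search to extremal instances of the problem. For the MISR, constant-factor approximations were obtained by \citet{Mit21} and \citet{Gal22} using cuts that may bend. Theorem~\ref{thm:main}(b) shows that straight cuts would not have sufficed.

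Binary space partitions use the same operation but count fragments instead of intact objects. Disjoint rectangles admit partitions with linearly many fragments \citep{PY92,dAF92}. Lemma~\ref{lem:four} is this known result, in a form that bounds the fragments of each rectangle, and a proof is included.

Several other standard devices appear below. The grouping in Section~\ref{sec:general} is a tree clustering in the style of \citet{Fre85}, and the count in Section~\ref{sec:loss} is the usual segment-tree count. Rapidly growing coordinates are used to control convex hulls, as in the stretched grids of \citet{BMN11}. Lemma~\ref{lem:blocks} is an elementary relative of the regularity lemma for words \citep{APP13}.

\subsection{Paper Organization}

Section~\ref{sec:model} gives the definitions and introduces a special case, called a spine instance. Section~\ref{sec:spine} describes a cutting algorithm for this case, which is analyzed in Section~\ref{sec:correct}. Section~\ref{sec:general} uses it to prove Theorem~\ref{thm:main}(a). Section~\ref{sec:hard} proves Theorem~\ref{thm:main}(b), and Section~\ref{sec:concl} closes the paper. Three supporting lemmas are proved in the appendices.

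\section{Model}\label{sec:model}

A \emph{rectangle} is a product of two nonempty bounded open intervals, called its $x$-range and its $y$-range. A \emph{family} is a finite set of pairwise disjoint rectangles. The $y$-coordinate of a point is called its \emph{height}, and $[k]$ stands for $\{1,\dots,k\}$.

\begin{definition}[Cutting]
A \emph{cutting} is a finite rooted binary tree whose nodes are open convex sets, called \emph{cells}. The root is an open axis-parallel box containing the closures of all the rectangles. Each internal cell $C$ has a line $\ell$ that meets it. The segment $C\cap\ell$ is the \emph{cut} of $C$, and the two components of $C\setminus\ell$ are its children. The cutting is \emph{axis-parallel} if all its cuts are horizontal or vertical.
\end{definition}

A cutting \emph{separates} a subfamily if no member of the subfamily meets a cut and no leaf contains two members. Thus $\sep^*(\F)$ is the largest size of a subfamily separated by some cutting, and $\sep(\F)$ is the largest size for axis-parallel cuttings. The choice of root box does not affect these numbers. Two immediate consequences of the definition are used repeatedly.

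\begin{property}\label{prop:basic}
If a cutting separates a subfamily, then it separates every subset of that subfamily. Moreover, each member of the subfamily is either contained in a given cell or disjoint from it.
\end{property}

Theorem~\ref{thm:main} also holds for disjoint closed rectangles that cuts may not touch. For (a), enlarge them slightly to disjoint open rectangles. For (b), the rectangles constructed below have disjoint closures.

\subsection{A Special Case: Spine Instances}

A \emph{spine instance} consists of a family $\F$ and a set of $m\ge1$ pairwise disjoint bounded open vertical segments, called \emph{spines}, such that each rectangle meets exactly one spine. That spine \emph{carries} the rectangle. The rectangles carried by one spine have disjoint $y$-ranges, so horizontal cuts separate them. The difficulty lies in treating all the spines at once.

\section{Cutting Algorithm for Spine Instances}\label{sec:spine}

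The algorithm in this section has the following guarantee.

\begin{proposition}\label{prop:spine}
Every spine instance with $m$ spines satisfies $\sep(\F)\ge|\F|/7-6m\log(4m)$.
\end{proposition}

It has two steps. The first gives up the rectangles on some of the spines, so that cuts can be made along those spines at no cost. The second splits recursively at median heights until each piece meets at most one spine.

\subsection{Step 1: Choose the live spines}

Call a horizontal line \emph{generic} if it contains no endpoint of a spine. Two spines are \emph{neighbors} if some generic line meets both and meets no spine between them.

\begin{lemma}\label{lem:color}
The spines can be colored with seven colors so that neighbors receive different colors.
\end{lemma}

\begin{proof}
Take any nonempty set $\Sigma$ of spines. Sweep a horizontal line upward, keeping the members of $\Sigma$ that meet it in left-to-right order. Process endpoints one at a time, with deletions first at equal heights. An insertion creates at most two new consecutive pairs, and a deletion at most one. Two members of $\Sigma$ that are neighbors are consecutive at some moment, so there are at most $3|\Sigma|$ such pairs. Hence some member of $\Sigma$ has at most six neighbors in $\Sigma$. Remove it, color the rest by induction, and give it a free color.
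\end{proof}

Choose a color whose spines carry at least $|\F|/7$ rectangles. These spines and their rectangles are called \emph{live}, and the other spines are \emph{dead}.

\begin{property}\label{prop:live}
No dead spine meets a live rectangle. On every generic line, there is a dead spine between any two live spines.
\end{property}

\subsection{Step 2: Split at median heights}

Let $Y$ be the set of heights of the endpoints of all spines, so $|Y|\le2m$. Choose a root box that contains all these endpoints. A spine \emph{spans} a box if it meets the box and has no endpoint in it. Such a spine crosses the box from bottom to top. Apply the following procedure to the root, which is in layer $0$.

\medskip
\noindent\textbf{Algorithm 1} (for a cell $C$ in layer $l$).
\begin{enumerate}
\item Cut $C$ along every dead spine that spans it. Call the resulting cells the \emph{regions} of $C$. If there is no such spine, $C$ is its own only region.
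\item Declare a region \emph{final} if it contains no endpoint of a spine.
\item Cut each remaining region horizontally, at a median element of the set of heights of $Y$ in its $y$-range. Apply the procedure to both children, in layer $l+1$.
\end{enumerate}

\section{Correctness of the Algorithm for Spine Instances}\label{sec:correct}

This section proves Proposition~\ref{prop:spine}. It first shows that the live rectangles that survive Algorithm 1 can be separated, and then bounds the number that do not survive.

\subsection{Feasibility}

The $y$-range of a cell in layer $l$ contains at most $2m/2^l$ heights of $Y$. Horizontal cuts are therefore made in at most $\log(2m)+1=\log(4m)$ layers, and the algorithm terminates. For a region $C$, let $e(C)$ be the number of spine endpoints in $C$, counted with multiplicity.

\begin{lemma}\label{lem:region}
Every region $C$ meets at most $2e(C)+1$ spines.
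\end{lemma}

\begin{proof}
At most $e(C)$ spines meet $C$ without spanning it. By line 1 of the algorithm, all spines that span $C$ are live. By Property~\ref{prop:live}, applied to a generic line through $C$, any two consecutive spanning spines have between them a dead spine that meets $C$. This dead spine does not span $C$, so it has an endpoint in $C$. Hence at most $e(C)+1$ spines span $C$.
\end{proof}

In particular, a final region meets at most one spine, and this spine carries all the rectangles contained in the region. Further horizontal cuts separate them. So the live rectangles that meet no cut of Algorithm 1 are separated by an axis-parallel cutting.

\subsection{Bounding the number of lost rectangles}\label{sec:loss}

\begin{proof}[Proof of Proposition~\ref{prop:spine}]
The vertical cuts lie on dead spines and meet no live rectangle. Charge each lost live rectangle to the first cut that meets it. This is the horizontal cut of a region $C$ containing the rectangle, so the spine of the rectangle meets $C$. A horizontal line meets at most one rectangle from each spine. By Lemma~\ref{lem:region}, and since $e(C)\ge1$, the cut is charged at most $3e(C)$ times.

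The regions of one layer are disjoint, so their values $e(C)$ sum to at most $2m$. Over all layers, at most $6m\log(4m)$ live rectangles are lost.
\end{proof}

\section{Cutting Algorithm for General Families}\label{sec:general}

This section proves Theorem~\ref{thm:main}(a) by reducing a general family to one spine instance and a collection of much smaller families. The reduction rests on the following statement.

\begin{proposition}\label{prop:coarse}
For every family of $N$ rectangles and every integer $K\ge1$, there is an axis-parallel cutting with at most $20N/K$ cuts in which each leaf meets at most $2K$ rectangles and each rectangle meets at most $15$ cuts.
\end{proposition}

\subsection{Algorithm}

The algorithm starts from a binary space partition \citep{PY92,dAF92}. The required form is proved in Appendix~\ref{app:four}.

\begin{lemma}\label{lem:four}
Every family has an axis-parallel cutting $\T$ in which each leaf meets at most one rectangle and each rectangle meets at most four leaves.
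\end{lemma}

The \emph{mass} $\mu(U)$ of a cell $U$ of $\T$ is the number of leaves in its subtree that meet a rectangle. The root has mass at most $4N$. A coarser cutting is obtained by filling a region with up to $K$ units of mass before each split. Apply the following procedure to the root.

\medskip
\noindent\textbf{Algorithm 2} (for a cell $U$ of $\T$).
\begin{enumerate}
\item If $\mu(U)\le2K$, make $U$ a leaf of the new cutting and stop.
\item Walk down $\T$ from $U$, always moving to a child of largest mass. Let $V$ be the last cell on this walk with $\mu(U)-\mu(V)\le K$.
\item Cut the box $V$ out of the box $U$ with at most four cuts along its sides. The outer pieces, of which there are at most four, become leaves.
\item Make the cut that $\T$ makes in $V$, and apply the procedure to both children of $V$.
\end{enumerate}
Line 4 is well defined because $\mu(V)>K\ge1$, so $V$ is not a leaf of $\T$.

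\subsection{Correctness}

\begin{proof}[Proof of Proposition~\ref{prop:coarse}]
We first show by induction that, if $\mu(U)>2K$, then line 4 is executed at most $\mu(U)/K-1$ times during the call on $U$. Let $V_1$ be the child of $V$ on the walk and $V_2$ the other child, so that $\mu(V_1)\ge\mu(V_2)$. The choice of $V$ gives $\mu(V_1)<\mu(U)-K$. There are three cases.
\begin{itemize}
\item If neither child has mass above $2K$, the count is $1\le\mu(U)/K-1$.
\item If only $V_1$ does, the count is at most $\mu(V_1)/K\le\mu(U)/K-1$.
\item If both do, it is at most $1+(\mu(V_1)+\mu(V_2))/K-2\le\mu(U)/K-1$.
\end{itemize}
Each execution of lines 3 and 4 makes at most five cuts, so there are at most $20N/K$ cuts.

Next, partition the leaves of $\T$ into groups. A call that stops in line 1 contributes the group of leaves in $U$. Any other call contributes the group of leaves in $U$ that are not in $V$. Each group has mass at most $2K$, and its call creates at most four new leaves. Up to finitely many segments, these new leaves cover the same set as the group does. Since rectangles are open, a rectangle that meets a new leaf also meets a leaf of the corresponding group.

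It follows that each new leaf meets at most $2K$ rectangles and that each rectangle meets at most $16$ new leaves. The cells that meet a given rectangle form a rooted subtree with at most $16$ leaves. Every cut that meets the rectangle belongs to a branching node of this subtree, so there are at most $15$ such cuts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $\rho(n)$ be the largest value of $|\F|/\sep(\F)$ over nonempty families with at most $n$ members. Clearly $\rho(n)\le n$, and the goal is to show $\rho(n)=O(\log^* n)$.

Put $c=2\cdot574\cdot120$, let $n>2^c$, and let $K=\lceil\log^2 n\rceil$. Take a family $\F$ with $1\le N\le n$ members and apply Proposition~\ref{prop:coarse}. Let $\mathcal A$ consist of the rectangles that meet a cut, and let $\mathcal Z=\F\setminus\mathcal A$. Each leaf contains at most $2K$ members of $\mathcal Z$. Continuing the cutting optimally inside each leaf gives
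\begin{equation}\label{eq:Z}
|\mathcal Z|\le\rho(2K)\,\sep(\F).
\end{equation}

Suppose that $\mathcal A$ is nonempty. After exchanging the axes if necessary, at least half of its members meet a vertical cut. Select each vertical cut independently with probability $1/15$. A rectangle that meets between $1$ and $15$ vertical cuts meets exactly one selected cut with probability at least
\[
\frac1{15}\Big(\frac{14}{15}\Big)^{14}>\frac1{15e}>\frac1{41}.
\]
So for some selection, at least $|\mathcal A|/82$ rectangles meet exactly one selected cut. Distinct cuts are disjoint open segments. These rectangles and the selected cuts therefore form a spine instance, with $m\le20N/K\le n/4$ spines. Proposition~\ref{prop:spine} gives
\begin{equation}\label{eq:A}
\sep(\F)\ge\frac{|\mathcal A|}{574}-\frac{120N}{\log n},
\end{equation}
which also holds when $\mathcal A$ is empty.

Since $N=|\mathcal A|+|\mathcal Z|$, inequalities \eqref{eq:Z} and \eqref{eq:A} imply
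\[
N\Big(1-\frac{c}{2\log n}\Big)\le\big(\rho(2K)+574\big)\sep(\F).
\]
As $c/(2\log n)\le1/2$, we obtain
\begin{equation}\label{eq:rec}
\rho(n)\le\Big(1+\frac c{\log n}\Big)\Big(\rho\big(2\lceil\log^2n\rceil\big)+574\Big).
\end{equation}
Let $\nu_0=n$ and $\nu_{i+1}=2\lceil\log^2\nu_i\rceil$, and let $t$ be the first index with $\nu_t\le2^c$. For $i<t$ we have $\nu_{i+2}\le\log\nu_i$ and $\log\nu_{i+1}\le\frac12\log\nu_i$. The first inequality gives $t\le2\log^*n$, and the second gives $\sum_{i<t}c/\log\nu_i\le2$. Iterating \eqref{eq:rec} yields $\rho(n)\le e^2(2^c+574t)=O(\log^*n)$.
\end{proof}

\section{Families That Are Hard to Cut}\label{sec:hard}

This section proves Theorem~\ref{thm:main}(b). Cuts may now have any direction. The construction stretches smaller examples vertically in a nonlinear way, and such a stretch need not preserve $\sep^*$. The induction therefore fixes the $y$-ranges first and chooses the $x$-ranges last.

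\begin{definition}[Hard list]
A finite list $\I$ of nonempty bounded open intervals, with repetitions allowed, is \emph{$\sigma$-hard} if the following holds for every increasing homeomorphism $\varphi$ of $\mathbb R$. There is a family $\F$ of rectangles with pairwise disjoint closures, whose list of $y$-ranges is $(\varphi(I))_{I\in\I}$, such that $\sep^*(\F)\le\sigma$.
\end{definition}

An affine change of the $x$-coordinate preserves $\sep^*$. The family $\F$, with its closures, can thus be placed in any prescribed open vertical slab.

\begin{proposition}\label{prop:step}
Suppose that there is a $\sigma$-hard list of $n$ intervals, where $\sigma\in[n]$. Then there is a $\sigma'$-hard list of $n'$ intervals, where $\sigma'\in[n']$, such that
\[
\frac{n'}{\sigma'}\ge\frac n\sigma+\frac18
\qquad\text{and}\qquad
n<n'\le2^{2^{8n^2}}.
\]
\end{proposition}

\subsection{Construction}

Let $\I$ be the given list. Set
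\[
G=2n,\qquad D=2G,\qquad M=G^D,\qquad b=8nM,\qquad k=b^M,\qquad T=2DM,\qquad w=\frac{T\sigma}4 .
\]
All of these are integers. The new family has $k$ \emph{bars}. Each bar consists of $w$ thin rectangles, called \emph{strips}, and has $T$ \emph{copies} of the old example attached to it. See Figure~\ref{fig:hard}.

\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=0.9]
\foreach \j in {1,...,5}{
  \draw[fill=black!60] ({0.6*\j},{0.4*\j-0.08}) rectangle ({6+0.6*\j},{0.4*\j+0.08});
  \draw[fill=blue!15] ({5.55+0.6*\j},{0.4*\j-2}) rectangle ({5.85+0.6*\j},{0.4*\j-0.18});
  \draw[fill=green!20] ({0.6*\j+0.15},{0.4*\j+0.18}) rectangle ({0.6*\j+0.45},{0.4*\j+2});
}
\node at (6,2.5) {bars};
\node[left] at (0.6,2) {upper copies};
\node[right] at (9,0.5) {lower copies};
\end{tikzpicture}
\caption{One round of the construction, not to scale. Each bar has copies hanging below its right end and copies standing above its left end.}
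\label{fig:hard}
\end{figure}

\paragraph{Bars and bands.}
For $j\in[k]$, the strips of bar $j$ receive $w$ open intervals with pairwise disjoint closures inside $(j-\frac14,j+\frac14)$. A \emph{scale} is an integer $a\in\{0,\dots,M-1\}$. The \emph{lower band} and the \emph{upper band} of bar $j$ at scale $a$ are
\[
\big(j+\tfrac12-b^{a+1},\ j+\tfrac12-b^{a}\big)
\qquad\text{and}\qquad
\big(j-\tfrac12+b^{a},\ j-\tfrac12+b^{a+1}\big).
\]
The lower band contains $[i-\frac14,i+\frac14]$ for every integer $i$ with $b^a\le j-i<b^{a+1}$. The upper band has the symmetric property.

\paragraph{Copies.}
For $d\in\{0,\dots,D\}$, divide the scales into \emph{blocks of level $d$}, each consisting of $G^d$ consecutive scales. A block of level $d\ge1$ is the union of $G$ blocks of level $d-1$, called its \emph{children}. Let $B(d,a)$ be the block of level $d$ that contains scale $a$. Fix numbers $y_0<\dots<y_G$ that include all endpoints of the intervals in $\I$.

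For each bar $j$, each $d\in[D]$ and each scale $a$, create two copies of $\I$. Let $a_0$ be the first scale of $B(d,a)$, and put $a_r=a_0+rG^{d-1}$ for $0\le r\le G$.
\begin{itemize}
\item The \emph{lower copy} $(j,d,a)$ is the image of $\I$ under an increasing homeomorphism that maps $\{y_0,\dots,y_G\}$ onto $\{j+\frac12-b^{a_r}:0\le r\le G\}$.
\item The \emph{upper copy} $(j,d,a)$ is defined in the same way from $\{j-\frac12+b^{a_r}:0\le r\le G\}$.
\end{itemize}
Each interval of $\I$ contains some interval $(y_{r-1},y_r)$, which gives the following.

\begin{property}\label{prop:copy}
Each interval of the lower copy $(j,d,a)$ lies below $j-\frac12$, and contains the lower bands of bar $j$ at all scales in some child of $B(d,a)$. The symmetric statement holds for upper copies.
\end{property}

The new list $\I'$ consists of the intervals of all strips and all copies. Its length is
\begin{equation}\label{eq:nprime}
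n'=k(Tn+w)=kT(n+\sigma/4).
\end{equation}

\paragraph{Horizontal placement.}
Let an increasing homeomorphism $\varphi$ be given, and apply it to all intervals and bands. Let $h$ be the smallest length of the $y$-range of a strip, let $H$ be the diameter of the union of all $y$-ranges, and put $\theta=h/(10H)\le1/10$. Every strip of bar $j$ receives the $x$-range
\[
\big(-1-\theta^{\,j},\ 1+\theta^{\,k+1-j}\big).
\]
The \emph{right column} and the \emph{left column} of bar $j$ are the vertical slabs over
\[
\big(1+\theta^{\,k+2-j},\ 1+2\theta^{\,k+2-j}\big)
\qquad\text{and}\qquad
\big(-1-2\theta^{\,j+1},\ -1-\theta^{\,j+1}\big).
\]
The $y$-ranges of a copy are the image of $\I$ under an increasing homeomorphism. Since $\I$ is $\sigma$-hard, each copy can be realized by a family with $\sep^*\le\sigma$. Place the lower copies of bar $j$ in disjoint slabs of its right column, and the upper copies in disjoint slabs of its left column. Call the resulting family $\F'$.

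The closures of its members are pairwise disjoint. Indeed, the columns are disjoint because $2\theta<1$. The bars $i<j$ do not reach the right column of bar $j$, and the bars $i\ge j$ lie strictly above its lower copies. The left columns are symmetric.

\subsection{Correctness}

Fix a cutting and a subfamily of $\F'$ that it separates, and call the members of this subfamily \emph{saved}. A bar is \emph{active} if it has a saved strip. For each active bar $j$, fix one saved strip $S_j$.

\begin{definition}[Exposure]
An active bar $j$ is \emph{exposed from below} at scale $a$ if there are active bars $p<q$ with $b^a\le j-q<j-p<b^{a+1}$, and a cell that contains $S_q$ and $S_j$ and is disjoint from $S_p$. Exposure \emph{from above} is defined symmetrically. An active bar is \emph{typical} if, at every scale, it is exposed from below or from above.
\end{definition}

The proof has three steps. Almost all active bars are typical, exposure destroys rectangles in the columns, and a typical bar loses a quarter of its copies entirely. The first step is the first-split argument.

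\begin{lemma}\label{lem:first}
At most $k/(4n)$ active bars are not typical.
\end{lemma}

\begin{proof}
Fix a scale $a$, and divide $[k]$ into windows of $b^{a+1}$ consecutive integers. We claim that each window contains at most $2b^a$ active bars that are exposed from neither side at scale $a$. This is clear for a window with at most one active bar.

Otherwise, consider the deepest cell that contains $S_j$ for all active bars $j$ of the window. It is not a leaf, and its cut divides these strips into two nonempty groups. All strips meet the line $x=0$, in the order of their bars. Since the two child cells are convex, one group lies entirely below the other. Let $p$ be the last bar of the lower group and $q$ the first bar of the upper group.

Every active bar $j\ge q+b^a$ of the window is exposed from below, as the child containing the upper group shows. Likewise, every active bar $j\le p-b^a$ of the window is exposed from above. No bar strictly between $p$ and $q$ is active, so the claim follows.

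Summing over the windows and the $M$ scales gives at most $2Mk/b=k/(4n)$ active bars that are not typical.
\end{proof}

\begin{lemma}\label{lem:destroy}
Suppose that bar $j$ is exposed from below at scale $a$. Then no saved rectangle in a lower copy of bar $j$ has a $y$-range that contains the lower band of bar $j$ at scale $a$. The symmetric statement holds for exposure from above and upper copies.
\end{lemma}

For axis-parallel cuts, the reason is visible in Figure~\ref{fig:hard}. The bottom side of the cell lies between $S_p$ and $S_q$ and is at least as wide as $S_j$, so it runs through the right column of bar $j$. Appendix~\ref{app:hard} gives the proof for cuts of any direction.

At each scale the cutter may choose the side from which a bar is exposed. The next lemma, also proved in Appendix~\ref{app:hard}, shows that no sequence of choices protects most of the copies. Suppose that every scale is labeled \emph{lower} or \emph{upper}. A block of level at least $1$ is \emph{full} for a label if each of its children contains a scale with that label.

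\begin{lemma}\label{lem:blocks}
For every labeling of the scales, there are at least $DM/2$ pairs $(d,a)$ with $d\in[D]$ such that $B(d,a)$ is full for at least one label.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Count the saved rectangles bar by bar, including with each bar those in its copies. By Property~\ref{prop:basic}, each copy contributes at most $\sigma$. An inactive bar therefore contributes at most $T\sigma$, and any bar contributes at most $T\sigma+w$.

Now let $j$ be typical, and label each scale by a side from which $j$ is exposed. If $B(d,a)$ is full for the label lower, then Property~\ref{prop:copy} and Lemma~\ref{lem:destroy} show that the lower copy $(j,d,a)$ has no saved rectangle. The same holds for the label upper and the upper copy. By Lemma~\ref{lem:blocks}, at least $DM/2=T/4$ copies of bar $j$ contribute nothing. So a typical bar contributes at most $w+\frac34T\sigma=T\sigma$.

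By Lemma~\ref{lem:first}, the number of saved rectangles is at most the integer
\[
\sigma':=kT\sigma+\frac{k}{4n}\,w=kT\sigma\Big(1+\frac1{16n}\Big).
\]
Since $\varphi$ was arbitrary, $\I'$ is $\sigma'$-hard. Using \eqref{eq:nprime} and $n/\sigma+\frac14\le2n$,
\[
\frac{n'}{\sigma'}\ge\Big(\frac n\sigma+\frac14\Big)\Big(1-\frac1{16n}\Big)\ge\frac n\sigma+\frac18 .
\]
In particular, $\sigma'\le n'$. Finally, $16\le M\le2^{4n^2}$ and $2n\le T=b\le M^2$, so
\[
n<n'\le2nTk\le M^{2M+4}\le2^{M^2}\le2^{2^{8n^2}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
A single interval is a $1$-hard list. Starting from it, Proposition~\ref{prop:step} yields families $\F_i$ of sizes $1=n_0<n_1<\cdots$ with
\[
\sep^*(\F_i)\le\frac{n_i}{1+i/8}
\qquad\text{and}\qquad
\log^*n_{i+1}\le\log^*n_i+O(1).
\]
Given $n$, choose $i$ with $n_i\le n<n_{i+1}$. Then $i+1=\Omega(\log^*n)$. Place $\lceil n/n_i\rceil$ translates of $\F_i$ side by side, and delete rectangles until exactly $n$ remain. By Property~\ref{prop:basic}, the resulting family $\F$ satisfies
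\[
\sep^*(\F)\le\Big\lceil\frac n{n_i}\Big\rceil\sep^*(\F_i)\le\frac{2n}{1+i/8}=O\Big(\frac n{\log^*n}\Big).\qedhere
\]
\end{proof}

\section{Conclusions}\label{sec:concl}

This paper shows that the number of rectangles that guillotine cuts can be guaranteed to save, out of $n$ disjoint axis-parallel ones, is $\Theta(n/\log^*n)$. The order is the same whether or not oblique cuts are allowed.

The two bounds meet because both reflect the logarithmic depth of recursive splitting. Splitting at medians takes $m$ stacks apart at a loss of $O(\log m)$ rectangles per stack. Conversely, any way of taking a long stack apart produces a split near a typical bar at every distance scale. In both directions, one stage of the argument corresponds to a bounded number of exponentiations.

The constants in Theorem~\ref{thm:main} are far apart, and part (a) concerns only the number of saved rectangles. Whether a fraction $\Omega(1/\log^*n)$ of the total weight can be saved when the rectangles have weights is not decided here.

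\appendix

\section{Remaining Proof for the Cutting Algorithm}\label{app:four}

\begin{proof}[Proof of Lemma~\ref{lem:four}]
Let $C=(x_1,x_2)\times(y_1,y_2)$ be a cell. A rectangle \emph{passes through the bottom} of $C$ if it meets $C$ and its $y$-range contains $y_1$. The other three sides are treated in the same way. A side is \emph{clear} if no rectangle passes through it. A cut of $C$ is \emph{legal} if it meets no rectangle that passes through one of the two sides parallel to the cut.

We make only legal cuts, and maintain that every cell still to be processed has a clear side. The root has four clear sides. A cell that meets at most one rectangle becomes a leaf. So let $C$ meet at least two rectangles, and assume by symmetry that its top is clear.

\emph{Case 1: some rectangle passes through the bottom.} Among these rectangles, let $R$ have the highest top edge, at height $y\le y_2$. If $y<y_2$, cut horizontally at $y$. This cut is legal by the choice of $R$, and the upper child has a clear top. In either event, let $C'=(x_1,x_2)\times(y_1,y)$.

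Cut $C'$ along each vertical edge of $R$ that meets $C'$. Such a cut lies on the boundary of $R$, so it meets no rectangle. The middle piece is contained in $R$ and becomes a leaf. In each of the other pieces, the newly cut side is clear. At least one cut is made in this case, since otherwise $C\subseteq R$.

\emph{Case 2: the bottom is also clear.} If a rectangle that meets $C$ has a horizontal edge at a height in $(y_1,y_2)$, cut at that height. The cut is legal, the upper child has a clear top, and the lower child has a clear bottom. Otherwise, all rectangles that meet $C$ have $y$-range $(y_1,y_2)$. Vertical cuts along their edges then meet no rectangle and leave pieces that each meet at most one.

All cuts lie on the finitely many lines spanned by edges of rectangles, so the process ends.

Suppose that a horizontal cut of a cell $C$ meets a rectangle $R$. Then $R$ passes through the top or the bottom of every proper descendant of $C$ that it meets. By legality, no horizontal cut of such a descendant meets $R$. The same holds for vertical cuts. In the subtree of cells that meet $R$, each root-to-leaf path therefore has at most two branching nodes, and $R$ meets at most four leaves.
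\end{proof}

\section{Remaining Proofs for the Hard Families}\label{app:hard}

\begin{proof}[Proof of Lemma~\ref{lem:destroy}]
A half-turn, with the bars renumbered by $j\mapsto k+1-j$, exchanges the two statements. It is enough to prove the first.

Let $p<q<j$ and the cell $C$ be as in the definition of exposure. Suppose that $Q$ is a saved rectangle in a lower copy of bar $j$ whose $y$-range contains the lower band at scale $a$. This band contains the closures of the $y$-ranges of $S_p$ and $S_q$. Hence $Q$ has points above $S_q$ and points below $S_p$, and all of $Q$ lies below $S_j$.

Put $\delta=\theta^{\,k+1-j}$, and let $\eta$ be the height of the center of $S_j$. The points $(0,\eta)$ and $(1+\delta/2,\eta)$ lie in $S_j$. Every point of $Q$ has the form $(1+\varepsilon,y)$ with $0<\varepsilon<2\theta\delta$.

We first show that $C$ contains $Q$. Take $z=(1+\varepsilon,y)\in Q$ above $S_q$, and set
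\[
\lambda=\frac{2\varepsilon}{\delta}<4\theta,
\qquad
y'=y-\frac{\lambda}{1-\lambda}\,(\eta-y).
\]
Then $z=(1-\lambda)\,(1,y')+\lambda\,(1+\delta/2,\eta)$. Since $\theta\le1/10$, we have $0<y-y'<7\theta H<h$. So $y'$ lies strictly between the bottom of $S_q$ and $\eta$. Both $S_q$ and $S_j$ meet the line $x=1$, and thus the convex cell $C$ contains $(1,y')$. It follows that $z\in C$. As $Q$ is saved, Property~\ref{prop:basic} gives $Q\subseteq C$.

Now take $z'=(1+\varepsilon,y'')\in Q$ below $S_p$. The segment from $z'$ to $(0,\eta)$ lies in $C$. It reaches the height of the center of $S_p$ at a point $(1-\lambda')z'+\lambda'(0,\eta)$, where
\[
1>\lambda'\ge\frac{h}{2H}=5\theta>\varepsilon .
\]
The $x$-coordinate of this point is $(1-\lambda')(1+\varepsilon)\in(0,1)$, so the point belongs to $S_p$. This contradicts $C\cap S_p=\emptyset$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:blocks}]
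Call a block \emph{mixed} if it contains both labels, and let $\beta_d$ be the fraction of blocks of level $d$ that are mixed. For $d\ge1$, let $\gamma_d$ be the fraction of blocks of level $d$ that are full for neither label.

A block that is not mixed is full for its only label. A block whose children are all mixed is full for both. Hence a block that is full for neither label is mixed and has at most $G-1$ mixed children. Since only mixed blocks have mixed children,
\[
\beta_{d-1}\le\beta_d-\frac{\gamma_d}{G}.
\]
Summing over $d\in[D]$ gives $\sum_d\gamma_d\le G=D/2$. For a fixed $d$, exactly $\gamma_dM$ scales $a$ lie in a block that is full for neither label. So at most $DM/2$ of the $DM$ pairs $(d,a)$ fail.
\end{proof}

\end{document}
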